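\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Homeo}{\operatorname{Homeo}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\sm}{\smallsetminus}

\title{Flattening bundles off links and Cantor sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every bundle of closed manifolds over a closed $n$--manifold has a flat topological connection on the complement of a codimension two submanifold, and also on the complement of a Cantor set of Hausdorff dimension at most $n-2$. This settles both parts of a question of Freedman and Krushkal in every dimension. More generally, in any lifting problem on a closed manifold of dimension at least three, deleting a Cantor set has exactly the effect of deleting a point and applying Quillen's plus construction. From this we determine which smooth bundles are smoothly flat off a Cantor set, and which closed manifolds are affine off a Cantor set.
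\end{abstract}

\maketitle

\section{Introduction}

A fiber bundle with structure group $G$ is \emph{flat} over an open subset $U$ of its base if it has local trivializations over $U$ whose transition functions are locally constant. When the fiber is a manifold $F$ and $G=\Homeo(F)$, this is a flat topological connection, that is, a foliation transverse to the fibers. We say that something holds \emph{off} a closed set if it holds over the complement.

Any bundle over a graph is flat, and the complement of the dual $(n-2)$--skeleton in a triangulated $n$--manifold deformation retracts to a graph. So every bundle is flat off a polyhedron of codimension two. Our starting point is that in dimension three this polyhedron can be traded for a link.

\begin{theorem}[Meigniez \cite{Me}, Freedman \cite{Fr}; see {\cite[\S1]{FK}}]\label{thm:three}
A manifold bundle over a $3$--manifold has a flat topological connection off some link.
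\end{theorem}

Freedman and Krushkal \cite{FK} list this beside theorems of Bing \cite{Bi} and Myers \cite{My} as three cases in which a link does the job of a $1$--complex. They proposed a fourth, the existence of \emph{filling links}. Leininger and Wu constructed filling links in all closed, orientable $3$--manifolds \cite{LW1}, and later filling knots \cite{LW2}. Freedman and Krushkal explain, however, that their first aim had been to carry the theme into higher dimensions, where the dual skeleton has singular strata of every dimension below its own. They left the following problem open.

\begin{question}[Freedman--Krushkal {\cite[Q3]{FK}}]\label{Q:FK}
Over a base of higher dimension, can a manifold bundle be flattened off a codimension two link? Can it even be flattened off a Cantor set?
\end{question}

We show that both answers are yes. A \emph{link} in a closed smooth manifold will mean a closed smooth submanifold of codimension two. It is \emph{framed} if its normal bundle is trivialized. Except in \S\ref{S:construction}, $V$ denotes a closed, connected, smooth manifold of dimension $n\geq 3$.

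\begin{theorem}\label{thm:main}
Let $F$ be a closed smooth manifold, and let $G$ be $\Homeo(F)$ or $\Diff^1(F)$. Every $F$--bundle over $V$ with structure group $G$ is flat
\begin{enumerate}
\item off some framed link, and
\item off some Cantor set of Hausdorff dimension at most $n-2$.
\end{enumerate}
\end{theorem}

The theorem is sharp in three ways. The dimension $n-2$ cannot be lowered, $C^1$ cannot be replaced by $C^2$, and the Cantor set must depend on the bundle; see \S\ref{S:sharp}.

Flatness is a lifting problem, and Theorem~\ref{thm:main} comes from a result about all such problems. Let $q\colon X\to Y$ be a map of connected CW complexes. A map $f\colon V\to Y$ \emph{lifts to $X$ over $U\subset V$} if there is a map $\ell\colon U\to X$ with $q\ell\simeq f|_U$. Let $P$ be the largest perfect subgroup of the kernel of $q_*\colon\pi_1X\to\pi_1Y$. It is normal in $\pi_1X$, and $q$ factors up to homotopy through Quillen's plus construction with respect to $P$:
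\[ X\xrightarrow{\ \alpha\ }X^+\xrightarrow{\ q^+\ }Y. \]

\begin{theorem}\label{thm:lift}
Let $q\colon X\to Y$ be as above, and let $f\colon V\to Y$ be a map.
\begin{enumerate}
\item If $f$ lifts to $X^+$, then $f$ lifts to $X$ off some framed link.
\item The map $f$ lifts to $X$ off some Cantor set if and only if it lifts to $X^+$ off a point. In that case the Cantor set can be chosen to have Hausdorff dimension at most $n-2$.
\end{enumerate}
\end{theorem}

A map is \emph{acyclic} if its homotopy fiber has the integral homology of a point. If $q$ is acyclic then $q^+$ is a homotopy equivalence, so the hypotheses of Theorem~\ref{thm:lift} hold for every $f$. Write $G^\delta$ for the group $G$ with the discrete topology. We quote the following deep theorem.

\begin{theorem}[Mather \cite{Ma}, Thurston \cite{Th}, Tsuboi \cite{Ts}; see also \cite{McD}]\label{thm:MT}
If $F$ is a closed smooth manifold and $G$ is $\Homeo(F)$ or $\Diff^1(F)$, then $BG^\delta\to BG$ is acyclic.
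\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main} from Theorems~\ref{thm:lift} and~\ref{thm:MT}]
A bundle is flat over $U$ exactly when its classifying map $V\to BG$ lifts to $BG^\delta$ over $U$. Apply Theorem~\ref{thm:lift} to the acyclic map $BG^\delta\to BG$.
\end{proof}

Part (2) of Theorem~\ref{thm:lift} is an equivalence, so it also decides the Cantor set question for structure groups where there are obstructions. For smooth bundles the answer is an $h$--principle.

\begin{theorem}\label{thm:smooth}
Let $B\to V$ be a smooth bundle with closed, connected fiber $F$ and structure group $\Diff^\infty(F)$. It is flat off some Cantor set if and only if, on the complement of one fiber, its vertical tangent bundle is the normal bundle of a smooth Haefliger structure. This condition always holds when $n=3$. If such a Haefliger structure exists on all of $B$, then the bundle is also flat off a framed link.
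\end{theorem}

For vector bundles we get a converse to the Chern--Weil vanishing theorem. An \emph{affine structure} is an atlas with affine transition maps; it need not be complete.

\begin{theorem}\label{thm:affine}
A real vector bundle of rank $m\geq n$ over $V$ is flat, with structure group $\GL_m(\R)$, off some Cantor set if and only if its rational Pontryagin classes vanish in all degrees less than $n$. The manifold $V$ has an affine structure off some Cantor set if and only if its tangent bundle satisfies this condition.
\end{theorem}

For instance, every closed $4$--manifold is affine off a Cantor set, while $\mathbb{CP}^3$ is not.

Earlier results in the direction of Question~\ref{Q:FK} mostly keep the base closed and change it by a cobordism. This is so for the Mather--Thurston theorem and its refinements \cite{Fr,Me,Na}, and for the work of Hausmann and Vogel on lifting through the plus construction \cite{HV}. Here the base is not changed. We know of no earlier answer to either half of the question for $n\geq4$.

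Our Cantor sets owe their main idea to extension theory. For a product fibration with countable acyclic fiber, the existence of sections off a zero-dimensional set is a case of Dranishnikov's generalized Eilenberg--Borsuk theorem \cite{Dr}. The use of the suspension in \S\ref{S:separate} is a fibered version of his use of joins. That a wild Cantor set can imitate a codimension two submanifold goes back to Antoine's necklace; see Daverman and Edwards \cite{DE}.

\bigskip

\noindent
{\bf Plan of the paper and idea of the proof.}
In \S\ref{S:acyclic} we review acyclic maps. Links are constructed in \S\ref{S:links}, without resolving any singularities of the dual skeleton. We attach $2$--cells to $X$ to kill $P$, observe that the lifting problem is solvable in the enlarged space, and take the preimage of the centers of the new cells.

Section~\ref{S:cantor} treats Cantor sets. The suspension of an acyclic space is contractible, and in \S\ref{S:separate} we use this to extend a partial lift across a wall that separates two given sets. In \S\ref{S:thin} we push the set where the lift is undefined close to a codimension two polyhedron. Alternating these two steps gives the Cantor set in \S\ref{S:construction}. The converse, in \S\ref{S:converse}, comes from Alexander duality. Section~\ref{S:flat} contains the applications, and Section~\ref{S:conclusion} proves the sharpness statements.

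\section{Acyclic maps and links}\label{S:acycliclinks}

This section proves part (1) of Theorem~\ref{thm:lift}, with a description of the lift near the link.

\subsection{Acyclic maps}\label{S:acyclic}

The facts in this subsection are standard \cite{HH}. We include the short proofs because we need the mapping cylinder itself.

Let $q\colon X\to Y$ be an acyclic map of path connected spaces. The homotopy sequence of the fiber shows that $q_*\colon \pi_1X\to\pi_1Y$ is onto with perfect kernel. The Serre spectral sequence shows that $q$ induces an isomorphism on homology for every local coefficient system on $Y$. Conversely, if $X$ is a connected CW complex, every perfect normal subgroup of $\pi_1X$ is the kernel of an acyclic map $X\to X^+$ to a CW complex. This is the plus construction.

Given another map $g\colon X\to Z$, let $D(q,g)$ be the double mapping cylinder. It is obtained from $X\times[0,1]$ by attaching $X\times\{0\}$ to $Y$ by $q$ and $X\times\{1\}$ to $Z$ by $g$.

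\begin{lemma}\label{lem:pushout}
Suppose $q$ is acyclic, $Z$ is path connected, and $\ker q_*\subset\ker g_*$. Then the inclusion $Z\to D(q,g)$ is a weak homotopy equivalence. In particular, so is the natural projection $r\colon D(q,q)\to Y$.
\end{lemma}

\begin{proof}
Put $D=D(q,g)$. Since $q_*$ is onto and $g_*$ kills its kernel, van Kampen's theorem gives $\pi_1Z\cong\pi_1D$. By excision, the homology of $(D,Z)$ with coefficients in $\Z[\pi_1D]$ is the relative homology of $q$ with local coefficients, which vanishes. The Hurewicz theorem gives the first statement. The second follows because $r$ is the identity on each end of the cylinder.
\end{proof}

\begin{corollary}\label{cor:universal}
Let $q\colon X\to Y$ be an acyclic map of connected CW complexes, and let $Z$ be a connected CW complex.
\begin{enumerate}
\item If $g\colon X\to Z$ kills $\ker q_*$, there is a map $\bar g\colon Y\to Z$ with $\bar gq\simeq g$.
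\item If $a,b\colon Y\to Z$ satisfy $aq\simeq bq$, then $a\simeq b$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (1), compose $Y\to D(q,g)$ with a homotopy inverse of $Z\to D(q,g)$. For (2), a homotopy from $aq$ to $bq$ defines a map $D(q,q)\to Z$ which restricts to $a$ and $b$ on the two ends. The two inclusions $Y\to D(q,q)$ are homotopic, since both are homotopy inverses of $r$.
\end{proof}

Part (1) supplies the factorization $q\simeq q^+\alpha$ of the introduction. Together, the two parts show that an acyclic map is determined up to homotopy equivalence by its domain and its kernel.

\subsection{Lifting off a link}\label{S:links}

\begin{proposition}\label{prop:link}
Let $q\colon X\to Y$ be an acyclic map of connected CW complexes. Let $\mathcal S$ be a set of cellular loops in $X$ that normally generate $\ker q_*$. For every $f\colon V\to Y$ there are a framed link $L\subset V$ and a lift $\ell\colon V\sm L\to X$ of $f$ with the following property. Each component $L_0$ of $L$ has a tubular neighborhood $L_0\times D^2$ on which
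\[ \ell(x,te^{i\theta})=s(e^{i\theta})\qquad (x\in L_0,\ 0<t\leq 1) \]
for some $s\in\mathcal S$. Moreover, $L$ is framed null-cobordant in $V$.
\end{proposition}

\begin{proof}
Form $X'$ by attaching a $2$--cell to $X$ along each $s\in\mathcal S$, and let $\iota\colon X\to X'$ be the inclusion. Each loop $qs$ is null-homotopic, so $q$ extends to a map $q'\colon X'\to Y$. Since $\iota$ kills $\ker q_*$, Corollary~\ref{cor:universal}(1) gives a map $j\colon Y\to X'$ with $jq\simeq\iota$. Then
\[ q'jq\simeq q'\iota=q, \]
so $q'j\simeq \mathrm{id}_Y$ by Corollary~\ref{cor:universal}(2). Thus $\varphi=jf$ is a lift of $f$ to $X'$ over all of $V$.

The image of $\varphi$ is compact, so it meets only finitely many of the new open cells. Let $O$ be the set of centers of the new cells. After a homotopy, $\varphi$ is smooth near $\varphi^{-1}(O)$ and transverse to $O$. Then $L=\varphi^{-1}(O)$ is a framed link. We may also assume that, on a tubular neighborhood $L_0\times D^2$ of each component, $\varphi$ is the projection onto a small round disk about a point of $O$.

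Radial projection in the new cells is a deformation retraction $\rho\colon X'\sm O\to X$. Put $\ell=\rho\varphi$ on $V\sm L$. It has the stated form near $L$, and
\[ q\ell=q'\iota\rho\varphi\simeq q'\varphi\simeq f\quad\text{on }V\sm L. \]

Finally, let $c\colon X'\to S^2$ send $X$ to the base point and each new open cell homeomorphically onto the rest of the sphere. Then $cjq\simeq c\iota$ is constant, so $cj$ is null-homotopic by Corollary~\ref{cor:universal}(2). The link $L$ is a framed regular fiber of the null-homotopic map $c\varphi$, and hence is framed null-cobordant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lift}(1)]
Let $f'\colon V\to X^+$ be a lift of $f$. Apply Proposition~\ref{prop:link} to $f'$ and the acyclic map $\alpha\colon X\to X^+$.
\end{proof}

\begin{remark}
Part (1) of Theorem~\ref{thm:lift} has no converse. The projection $S^2\times S^{n-2}\to S^2$ lifts to a point off the framed link $\{*\}\times S^{n-2}$, but it is not null-homotopic.
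\end{remark}

\section{Lifting off a Cantor set}\label{S:cantor}

We now prove part (2) of Theorem~\ref{thm:lift}. It is convenient to work with sections. Given $q\colon X\to Y$ and a map $f$ from a space $W$ to $Y$, let
\[ E_f=\{(w,x,\gamma)\mid w\in W,\ x\in X,\ \gamma\text{ is a path in $Y$ from $f(w)$ to $q(x)$}\}. \]
The projection $E_f\to W$ is a fibration whose fibers are the homotopy fibers of $q$. It has a section over $U\subset W$ exactly when $f$ lifts to $X$ over $U$.

\subsection{Separating the singular set}\label{S:separate}

The next lemma is the only step of the construction that uses acyclicity.

\begin{lemma}\label{lem:separate}
Let $p\colon E\to W$ be a fibration with acyclic fibers over a compact, connected polyhedron. Let $A$, $K_0$, $K_1$ be subpolyhedra with $K_0\cap K_1=\emptyset$, and let $s$ be a section over $A$. Then $s$ extends to a section over a subpolyhedron $A'\supset A$ such that $W\sm A'$ is a disjoint union of open sets $U_0$ and $U_1$ with
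\[ K_0\cap U_1=K_1\cap U_0=\emptyset. \]
\end{lemma}

\begin{proof}
Let $D=D(p,p)$ be the fiberwise suspension, and let $W_0,W_1\subset D$ be its two ends, each a copy of $W$. It has a height function $h\colon D\to[0,1]$ with $h^{-1}((0,1))=E\times(0,1)$. By Lemma~\ref{lem:pushout}, the projection $r\colon D\to W$ is a weak homotopy equivalence.

Choose a continuous $u\colon W\to[0,1]$ equal to $0$ on $K_0$ and to $1$ on $K_1$. On $T=A\cup K_0\cup K_1$ define a map $\sigma\colon T\to D$ by
\[ \sigma(w)=\begin{cases} [s(w),u(w)] & \text{if } w\in A,\\ \text{the copy of $w$ in $W_i$} & \text{if } w\in K_i. \end{cases} \]
The formulas agree on $A\cap K_i$, so $\sigma$ is continuous, and $r\sigma$ is the inclusion of $T$. Since $r$ is a weak equivalence and $(W,T)$ is a CW pair, $\sigma$ extends to a map $\sigma\colon W\to D$ with $r\sigma\simeq\mathrm{id}_W$ relative to $T$; see \cite[Theorem~7.6.22]{Sp}.

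Put $t=h\sigma\colon W\to[0,1]$, so that $t=i$ on $K_i$. By taking a fine subdivision, we can choose a subpolyhedron $Q$ with
\[ t^{-1}(\tfrac12)\subset Q\subset t^{-1}((0,1)). \]
On $Q$ we have $\sigma=(e,t)$ for a continuous map $e\colon Q\to E$ which equals $s$ on $Q\cap A$. The map $pe=r\sigma|_Q$ is homotopic to the inclusion of $Q$ relative to $Q\cap A$. Lift this homotopy to $E$, starting at $e$ and keeping it stationary on $Q\cap A$. It ends at a section over $Q$ that agrees with $s$ on $Q\cap A$.

Hence $s$ extends over $A'=A\cup Q$. The sets $U_0=\{t<\frac12\}\sm A'$ and $U_1=\{t>\frac12\}\sm A'$ have the required properties.
\end{proof}

\subsection{Thinning the singular set}\label{S:thin}

The second step is a relative form of the observation with which the paper began.

\begin{lemma}\label{lem:thin}
Let $p\colon E\to W$ be a fibration with nonempty, path connected fibers over a compact polyhedron of dimension at most $n$. Let $s$ be a section over a subpolyhedron $A$. There is a subpolyhedron $R\subset W\sm A$ of dimension at most $n-2$ with the following property. For every neighborhood $N$ of $R$, the section $s$ extends over a subpolyhedron that contains $W\sm N$ and is a neighborhood of $A$ in $W$.
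\end{lemma}

\begin{proof}
Triangulate $W$ with $A$ as a subcomplex, and let $A_1$ be the union of $A$ and the $1$--skeleton. As the fibers are path connected, $s$ extends over $A_1$. Let $R$ be the union of the simplices of the barycentric subdivision that miss $A_1$. These correspond to chains of simplices of $W$ whose dimensions lie between $2$ and $n$, so $\dim R\leq n-2$.

Let $\lambda\colon W\to[0,1]$ be linear on the simplices of the subdivision, equal to $0$ on $A_1$, and equal to $1$ on $R$. For $0<c<1$, the subpolyhedron $\lambda^{-1}([0,c])$ is a neighborhood of $A_1$ that deformation retracts to $A_1$. The section therefore extends over it. It contains $W\sm N$ when $c$ is close enough to $1$.
\end{proof}

\subsection{Construction of the Cantor set}\label{S:construction}

In this subsection the manifold need not be compact. Polyhedra are taken with respect to a fixed smooth triangulation, and distances with respect to a fixed Riemannian metric.

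\begin{proposition}\label{prop:cantor}
Let $V$ be a connected smooth manifold without boundary, of dimension $n\geq 2$. Let $p\colon E\to V$ be a fibration with acyclic fibers, and let $s$ be a section over a compact subpolyhedron $A_0$, possibly empty. Then $s$ extends to a section off a closed set $C\subset V\sm A_0$. The set $C$ is a countable union of compact, totally disconnected sets, and it has Hausdorff dimension at most $n-2$.
\end{proposition}

\begin{proof}
Exhaust $V$ by compact, connected subpolyhedra $W_0,W_1,\dots$ with $A_0\subset W_0$ and $W_{j-1}\subset\operatorname{int}W_j$. If $V$ is compact, take every $W_j$ to be $V$. Let $(K_0^j,K_1^j)$, $j\geq1$, run through the pairs of disjoint closed simplices in the iterated barycentric subdivisions of $V$, with each pair occurring infinitely often.

We extend $s$ inductively over compact subpolyhedra $A_j\subset W_j$. Suppose $s$ is defined on $A_{j-1}$. Apply Lemma~\ref{lem:separate} in $W_j$ to $A_{j-1}$ and the sets $K_i^j\cap W_j$. This extends $s$ over a subpolyhedron $A_j'$ and gives a partition
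\[ W_j\sm A_j'=U_0^j\sqcup U_1^j. \]
Next apply Lemma~\ref{lem:thin} in $W_j$ to $A_j'$, obtaining a compact polyhedron $R_j$ of dimension at most $n-2$. It is a finite union of smooth simplices. So there is a constant $c_j$ such that, for all $\delta\in(0,1]$, it can be covered by at most $c_j\delta^{-(n-2)}$ balls of radius $\delta$. Choose $\delta_j>0$ with
\[ \delta_j\leq 1/j\qquad\text{and}\qquad c_j\delta_j^{1/j}\leq 1. \]
Lemma~\ref{lem:thin} extends $s$ over a subpolyhedron $A_j\subset W_j$ which is a neighborhood of $A_j'$ in $W_j$, and whose complement in $W_j$ lies within distance $\delta_j$ of $R_j$.

Since $A_{j-1}\subset\operatorname{int}W_j$, we have $A_{j-1}\subset\operatorname{int}A_j$. Thus $\bigcup_jA_j$ is open and $s$ is continuous on it. Let $C$ be its complement, and put $C_m=C\cap W_m$. Each $C_m$ is compact.

Let $x$ and $y$ be distinct points of $C_m$. Choose $j\geq m$ with $x\in K_0^j$ and $y\in K_1^j$. The disjoint sets $U_0^j$ and $U_1^j$ are open in $W_j$ and cover $C_m$. Moreover $x\notin U_1^j$ and $y\notin U_0^j$. Hence $C_m$ is totally disconnected.

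Finally, for $j\geq m$ the set $C_m$ is covered by at most $c_j\delta_j^{-(n-2)}$ sets of diameter at most $4\delta_j$. If $d>n-2$, the sum of the $d$--th powers of these diameters is at most
\[ 4^dc_j\delta_j^{\,d-(n-2)}\leq 4^d\delta_j^{\,d-(n-2)-1/j}, \]
which tends to $0$ as $j\to\infty$. So each $C_m$, and therefore $C$, has Hausdorff dimension at most $n-2$.
\end{proof}

The set produced above may have isolated points. This is easily repaired.

\begin{lemma}\label{lem:perfect}
Let $C$ be a compact subset of a nonempty open set $N\subset V$. Suppose $C$ is a countable union of compact, totally disconnected sets. Then $C$ lies in a Cantor set $C'\subset N$ such that $C'\sm C$ has Hausdorff dimension zero.
\end{lemma}

\begin{proof}
We may assume that $C$ is nonempty. Let $(x_i)$ be a dense sequence in $C$. Choose Cantor sets $Z_i\subset N$ of Hausdorff dimension zero, with $x_i\in Z_i$ and diameters tending to $0$. The set $C'=C\cup\bigcup_iZ_i$ is compact and has no isolated points. It has topological dimension zero by the countable sum theorem of dimension theory. So it is a Cantor set.
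\end{proof}

\subsection{The converse and the proof of Theorem~\ref{thm:lift}}\label{S:converse}

From now on $V$ is again closed, of dimension $n\geq3$. Fix a point $x_0\in V$ and put $V_0=V\sm\{x_0\}$. This space has the homotopy type of a finite complex of dimension at most $n-1$.

\begin{lemma}\label{lem:duality}
Let $C\subset V$ be a Cantor set, and put $U=V\sm C$. Then $U$ is connected, and $\pi_1U\to\pi_1V$ is onto with perfect kernel. For $k<n$, the groups $H_k(V,U)$ and $H^k(V,U)$ vanish for all local coefficient systems on $V$.
\end{lemma}

\begin{proof}
Let $\widetilde U$ and $\widetilde C$ be the preimages of $U$ and $C$ in the universal cover $\widetilde V$. Duality \cite[\S VIII.7]{Do} gives
\[ H_k(\widetilde V,\widetilde U;\Z)\cong \check H^{n-k}_c(\widetilde C;\Z). \]
This vanishes for $k<n$, because $\widetilde C$ is zero-dimensional. The cases $k=1,2$ show that $\widetilde U$ is connected and $H_1(\widetilde U)=0$, which gives the first two claims. The singular chain complex of $(\widetilde V,\widetilde U)$ is free over $\Z[\pi_1V]$ and exact in degrees less than $n$, which gives the last.
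\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lift}(2)]
Suppose first that $f'\colon V_0\to X^+$ is a lift of $f|_{V_0}$. Since $\alpha\colon X\to X^+$ is acyclic, the fibration $E_{f'}\to V_0$ has acyclic fibers. By Proposition~\ref{prop:cantor}, it has a section off a closed subset $C$ of $V_0$. The set $C\cup\{x_0\}$ is compact. Lemma~\ref{lem:perfect} places it in a Cantor set of Hausdorff dimension at most $n-2$. Off this Cantor set we have a map $\ell$ to $X$ with $q\ell\simeq q^+\alpha\ell\simeq q^+f'\simeq f$.

Conversely, suppose that $\ell\colon U\to X$ is a lift of $f$, where $U$ is the complement of a Cantor set. Let $i\colon U\to V$ be the inclusion. By Lemma~\ref{lem:duality}, the kernel $N$ of $i_*$ is perfect. Let $a\colon U\to U^+$ be the plus construction with respect to $N$, and write $i\simeq i^+a$.

The map $i^+\colon U^+\to V$ is an isomorphism on $\pi_1$. Since $a$ is acyclic, Lemma~\ref{lem:duality} shows that the relative homology of $i^+$ with coefficients in $\Z[\pi_1V]$ vanishes in degrees less than $n$. By the Hurewicz theorem, $i^+$ is $(n-1)$--connected. Hence there is a map $b\colon V_0\to U^+$ such that $i^+b$ is homotopic to the inclusion of $V_0$.

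The group $\ell_*(N)$ is perfect, and $q_*$ kills it because $q\ell\simeq fi$. So $\ell_*(N)\subset P$. Corollary~\ref{cor:universal}(1) now gives a map $\ell^+\colon U^+\to X^+$ with $\ell^+a\simeq\alpha\ell$. We have
\[ q^+\ell^+a\simeq q\ell\simeq fi\simeq fi^+a, \]
so $q^+\ell^+\simeq fi^+$ by Corollary~\ref{cor:universal}(2). Thus $\ell^+b\colon V_0\to X^+$ is a lift of $f|_{V_0}$.
\end{proof}

\section{Flat connections}\label{S:flat}

Theorem~\ref{thm:main} is now proved. Here we refine it, and then prove Theorems~\ref{thm:smooth} and~\ref{thm:affine}.

\subsection{Topological connections}

The singularity of the connection along the link can be prescribed. Write $\Homeo_0(F)$ for the identity component of $\Homeo(F)$.

\begin{proposition}\label{prop:holonomy}
In Theorem~\ref{thm:main}, suppose that $F$ is connected and $G=\Homeo(F)$. Let $g$ be any nontrivial element of $\Homeo_0(F)$. The link $L$ can be chosen framed null-cobordant, with holonomy conjugate to $g$ around every meridian and trivial along the framed push-off of every component. The Cantor set can be chosen inside any nonempty open set $N$ containing $L$.
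\end{proposition}

\begin{proof}
The kernel of $\pi_1BG^\delta\to\pi_1BG$ is $\Homeo_0(F)$, which is a simple group \cite{Fi,EK}. So Proposition~\ref{prop:link} applies with $\mathcal S=\{g\}$, and gives the first statement.

Choose a subpolyhedron $A_0$ with $V\sm N\subset A_0\subset V\sm L$. The lift off $L$ gives a section of $E_f$ over $A_0$, where $f$ is the classifying map. Now apply Proposition~\ref{prop:cantor} and Lemma~\ref{lem:perfect}.
\end{proof}

\subsection{Smooth connections}

Let $F$ be a closed, connected smooth manifold of dimension $k\geq1$, and put $G=\Diff^\infty(F)$. Let $B\Gamma_k$ be Haefliger's classifying space for smooth Haefliger structures of codimension $k$. Let $\nu\colon B\Gamma_k\to B\GL_k(\R)$ classify the normal bundle $\nu^*\gamma$. Write $\mathcal B$ for the $G$--space of bundle maps $TF\to\nu^*\gamma$. It is weakly equivalent to the space of lifts through $\nu$ of the classifying map of $TF$. We use two results.

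\begin{itemize}
\item The homotopy fiber of $\nu$ is $(k+1)$--connected \cite{Th}.
\item The map $q\colon BG^\delta\to BG$ factors as
\[ BG^\delta\xrightarrow{\ \beta\ }EG\times_G\mathcal B\longrightarrow BG \]
with $\beta$ acyclic. This is the Mather--Thurston theorem \cite{Th}, in the equivariant form given by Nariman \cite{Na}.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
Since $F$ has dimension $k$, the first result and obstruction theory show that $\mathcal B$ is simply connected. So $EG\times_G\mathcal B\to BG$ is an isomorphism on $\pi_1$, and $\ker\beta_*=\ker q_*$. This group is perfect because $\beta$ is acyclic. Hence $EG\times_G\mathcal B$ is the space $X^+$ associated to $q$.

A lift of the classifying map to $EG\times_G\mathcal B$ over $U\subset V$ amounts to a section over $U$ of the associated bundle with fiber $\mathcal B$. This is a bundle map from the vertical tangent bundle of $B|_U$ to $\nu^*\gamma$. Such a map exists exactly when the vertical tangent bundle of $B|_U$ is the normal bundle of a Haefliger structure. The statements about Cantor sets and links now follow from Theorem~\ref{thm:lift}.

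If $n=3$, then $B|_{V_0}$ has the homotopy type of a complex of dimension at most $k+2$. By the first result, every map from such a complex to $B\GL_k(\R)$ lifts through $\nu$.
\end{proof}

\subsection{Linear connections and affine structures}

Consider the map $q\colon B\GL_m(\R)^\delta\to B\GL_m(\R)$. The largest perfect subgroup of $\ker q_*$ is $\SL_m(\R)$. Write $X_m^+$ for the corresponding plus construction, where $m\leq\infty$. We use three results.

\begin{itemize}
\item The map of spectra $K(\R)\to ko$, whose infinite loop map on identity components is $X_\infty^+\to BO$, is an isomorphism on homotopy groups with finite coefficients (Suslin \cite{Su}).
\item The map $H_i(\SL_m(\R)^\delta;\Z)\to H_i(\SL_{m+1}(\R)^\delta;\Z)$ is an isomorphism for $i<m$ and is onto for $i=m$ (Hutchinson--Tao \cite{HT}).
\item Let $U$ be a connected, noncompact manifold, and let $\mathcal F$ be a foliation of a manifold $M$. Suppose a map $U\to M$ is covered by a fiberwise surjective map from $TU$ to the normal bundle of $\mathcal F$. Then it is homotopic to a map transverse to $\mathcal F$ (Gromov \cite{Gr}, Phillips \cite{Ph}).
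\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thm:affine}]
Suppose that a vector bundle $\xi$ is flat over the complement $U$ of a Cantor set. By Chern--Weil theory, its real Pontryagin classes vanish on $U$. By Lemma~\ref{lem:duality}, restriction from $V$ to $U$ is injective on cohomology in degrees less than $n$. So the condition is necessary. An affine structure on $U$ makes $TU$ flat, so it is also necessary in the second statement.

Conversely, suppose that $\xi$ has rank $m\geq n$ and satisfies the condition. Then all rational Pontryagin classes of $\xi|_{V_0}$ vanish, so its stable class in $\widetilde{ko}^0(V_0)=[V_0,BO]$ is torsion. Let $\Psi$ be the cofiber of $K(\R)\to ko$. By Suslin's theorem its homotopy groups are uniquely divisible, so $\widetilde\Psi^0(V_0)$ is a rational vector space. The exact sequence
\[ [V_0,X_\infty^+]\longrightarrow[V_0,BO]\longrightarrow\widetilde\Psi^0(V_0) \]
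shows that the stable class of $\xi|_{V_0}$ lifts to $X_\infty^+$.

The map $X_m^+\to X_\infty^+$ is an isomorphism on $\pi_1=\R^\times$. The universal covers of these spaces have the homology of $\SL_m(\R)^\delta$ and $\SL_\infty(\R)^\delta$. By the Hutchinson--Tao theorem the map is $m$--connected, so we can lift further to a map $V_0\to X_m^+$. Its composite with $q^+$ classifies a bundle of rank $m$ that is stably isomorphic to $\xi|_{V_0}$. The two bundles are isomorphic, because $V_0$ is homotopy equivalent to a complex of dimension less than $m$. So the classifying map of $\xi$ lifts to $X_m^+$ off a point. By Theorem~\ref{thm:lift}(2), $\xi$ is flat over the complement $U$ of a Cantor set.

Now take $\xi=TV$. Let $M$ be the total space of a flat vector bundle isomorphic to $TU$, and let $\mathcal F$ be its horizontal foliation. The normal bundle of $\mathcal F$ pulls back under the zero section to $TU$. Since $U$ is connected and noncompact, the Gromov--Phillips theorem gives a map $U\to M$ transverse to $\mathcal F$. Compose it with the local projections to $\R^n$ along the leaves of $\mathcal F$. The resulting maps are local diffeomorphisms that differ on overlaps by locally constant elements of $\GL_n(\R)$. They define an affine structure on $U$.
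\end{proof}

\section{Concluding remarks}\label{S:conclusion}

\subsection{Sharpness}\label{S:sharp}

We justify the three claims made after Theorem~\ref{thm:main}. Let $\mathcal H^d$ denote $d$--dimensional Hausdorff measure.

\begin{proposition}
\leavevmode
\begin{enumerate}
\item Suppose that an oriented circle bundle over $V$ has nonzero Euler number on some map $S^2\to V$. If it has a flat topological connection off a compact set $Z$, then $\mathcal H^{n-2}(Z)>0$.
\item The twistor bundle $S^2\to\mathbb{CP}^9\to\mathbb{HP}^4$, with structure group $\Diff^2(S^2)$, is not flat off any Cantor set or any framed link.
\item If $H^2(V;\Q)\neq0$, there is no Cantor set off which all circle bundles over $V$ have flat topological connections.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Suppose that $\mathcal H^{n-2}(Z)=0$. Make the map of $S^2$ smooth, and include it in a family of maps given by a submersion $\Phi\colon S^2\times\R^N\to V$. In local coordinates $\Phi^{-1}(Z)$ lies in $Z\times\R^{N+2-n}$, so it has $\mathcal H^N$--measure zero. Its projection to $\R^N$ is therefore null, and some member of the family misses $Z$. The bundle pulls back under this member to a flat bundle over $S^2$. A flat bundle over $S^2$ is trivial, which is a contradiction.

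(2) Let $u$ generate $H^4(\mathbb{HP}^4;\R)$. The first Pontryagin class of the vertical tangent bundle is the pullback of a nonzero multiple of $u$. Suppose the bundle is flat over $U$. The vertical tangent bundle is then normal to a $C^2$ foliation of codimension two. By Bott's vanishing theorem \cite{Bo}, the square of its first Pontryagin class is zero over $U$. The Leray--Hirsch theorem gives $u^2|_U=0$.

If $U$ is the complement of a Cantor set, this contradicts Lemma~\ref{lem:duality}. If $U$ is the complement of a framed link $L$, then $u^2$ is pulled back from the Thom space of the trivial normal bundle of $L$. That space is a suspension, so its cup products vanish. Hence $u^4=0$, which is false.

(3) Let $C$ be a Cantor set, and let $e\in H^2(V;\Z)$ have infinite order. By Lemma~\ref{lem:duality}, the map $H_2(V\sm C)\to H_2(V)$ is onto. So $e$ is nonzero on some closed oriented surface mapped into $V\sm C$. The Milnor--Wood inequality \cite{Wo} bounds the Euler numbers of flat circle bundles over this surface. Thus the circle bundle with Euler class $me$ is not flat off $C$ when $m$ is large.
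\end{proof}

\subsection{Questions}

Our links come from transversality, and we have no control over the number of their components. Leininger and Wu were able to improve their filling links to knots \cite{LW2}, which suggests the following.

\begin{question}
Can the link in Theorem~\ref{thm:main} always be chosen connected?
\end{question}

Theorem~\ref{thm:affine} gives an exact condition for Cantor sets. For links we have only the sufficient condition of Theorem~\ref{thm:lift}(1).

\begin{question}
Which vector bundles are flat off a link?
\end{question}

\end{document}
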